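\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fd}{\mathfrak d}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Symmetric differentials and Golod--Shafarevich groups]{Symmetric differentials and Golod--Shafarevich fundamental groups}
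\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Esnault asked whether a smooth complex projective variety $X$ with infinite fundamental group must carry a nonzero symmetric differential. We prove the following, in every dimension and with no linearity assumption.
\begin{enumerate}[label=(\alph*)]
\item The answer is yes if a finite index subgroup of $\pi_1(X)$ maps densely to a Golod--Shafarevich pro-$p$ group.
\item If $X$ has no symmetric differentials, then $b_1(Y,\bF_p)^2\le 4b_2(Y,\bF_p)$ for every finite \'etale cover $Y$ and every prime $p$.
\end{enumerate}
The main tool is an upper bound for Seshadri constants on certain covers of $X\times X$, which we obtain by a transcendence argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Main results}

\subsection{On a question of Esnault}
Let $X$ be a smooth complex projective variety. A \emph{symmetric differential} on $X$ is a nonzero section of $\Sym^m\Omega_X$ for some $m>0$. Esnault asked whether $X$ has one as soon as $\pi_1(X)$ is infinite; see \cite{BKT13}. If the abelianization of $\pi_1(X)$ is infinite, this follows from the Hodge decomposition. Brunebarbe, Klingler and Totaro \cite{BKT13} proved it when $\pi_1(X)$ has a linear representation with infinite image over some field. Their proof takes that representation as its input, through Higgs bundles, harmonic maps to buildings and period maps.

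The Golod--Shafarevich inequality is a classical way of proving that a group is infinite without producing any representation. Let $F$ be the free pro-$p$ group of rank $d$, and let $\deg$ be the degree function of its Zassenhaus filtration. A pro-$p$ group is \emph{Golod--Shafarevich} if it has a presentation $F/\langle\!\langle\mathcal R\rangle\!\rangle$ such that
\begin{equation}\label{eq:GS}
1-dt+\sum_{r\in\mathcal R}t^{\deg r}<0\qquad\text{for some }t\in(0,1).
\end{equation}
Our main theorem answers Esnault's question whenever the fundamental group is infinite for this reason.

\begin{thmx}[$\subset$ Theorem \ref{thm:main}]\label{A}
Let $X$ be a smooth complex projective variety. Assume that a finite index subgroup of $\pi_1(X)$ has a homomorphism with dense image to a Golod--Shafarevich pro-$p$ group. Then $X$ carries a symmetric differential.

More precisely, a finite \'etale cover of $X$ has a dominant rational map to a smooth projective variety $B$ of positive dimension such that $\Omega_B$ is big or $H^0(B,\Omega_B)\neq0$.
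\end{thmx}

The theorem applies if $\pi_1(X)$ has a quotient which is an abstract Golod--Shafarevich group; see \cite{Ers12} for a survey of these groups. They include Golod's infinite torsion groups, all of whose linear representations have finite image. They also include groups with Kazhdan's property (T) \cite{Ers08}.

We do not settle Esnault's question for arbitrary fundamental groups. The proof needs finite covers with large first homology, and it says nothing about groups with few finite quotients.

\subsection{Homology of finite covers}
Theorem \ref{A} gives a criterion for the existence of symmetric differentials which involves only two Betti numbers.

\begin{corx}\label{B}
Let $X$ be a smooth complex projective variety without symmetric differentials. Then, for every connected finite \'etale cover $Y\to X$ and every prime $p$,
\[
b_1(Y,\bF_p)^2\le 4\,b_2(Y,\bF_p).
\]
In particular $H_1(Y,\bZ)$ is generated by at most $C\sqrt{\deg(Y/X)}$ elements, where $C$ depends only on $X$.
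\end{corx}

\subsection{Seshadri constants on difference covers}
Fix a prime $p$ and a very ample line bundle $A$ on $X$, and put $n=\dim X\ge1$.

\begin{dfn}\label{def:diff}
Let $\widetilde Y\to X$ be a connected Galois \'etale cover whose degree $e$ is a power of $p$. Let $T$ be an abelian normal subgroup of its Galois group, and put $Y=\widetilde Y/T$ and $Q=\Gal(Y/X)$. The associated \emph{difference cover} is
\[
Z=(\widetilde Y\times\widetilde Y)/T,
\]
where $T$ acts diagonally. We write $L$ for the pullback of $A\boxtimes A$ to $Z$.
\end{dfn}

The action of $T$ on the first factor makes $Z\to Y\times Y$ a Galois \'etale cover with group $T$. The diagonal of $\widetilde Y\times\widetilde Y$ gives a subvariety $\Delta\simeq Y$ of $Z$, whose conormal bundle is $\Omega_Y$. We denote by $\diam Q$ the largest diameter of a Cayley graph of $Q$.

\begin{thmx}[= Theorem \ref{thm:seshadri}]\label{C}
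Assume that $\Omega_X$ is not big. There is a constant $C=C(X,A)$ such that, for every difference cover, the Seshadri constant of $L$ at a very general point of $Z$ satisfies
\[
\varepsilon(L)\le C^{1+\diam Q}(1+\log e)^{2n-1}.
\]
\end{thmx}

The order of $T$ enters this bound only through its logarithm. The proof uses an interpolation determinant in the sense of Laurent \cite{Lau91}, and it involves all Galois conjugates of $Z$, as in \cite{MW93,Bos01}. Counting sections along a subvariety that lifts to a cover is a technique of Napier and Ramachandran \cite{NR98}.

\subsection{Structure of the paper}
Section \ref{sec:prelim} contains three preliminary lemmas, and Section \ref{sec:trans} proves Theorem \ref{C}. In Section \ref{sec:curves} we show that a small Seshadri constant on $Z$ produces curves on $Y$ with small degree and small monodromy in $T$. Section \ref{sec:GS} develops the group theory that excludes such curves. Theorem \ref{A} and Corollary \ref{B} are proved in Section \ref{sec:proof}.

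\subsection*{Convention and notation}
\begin{itemize}[leftmargin=2em]
\item Varieties and curves are irreducible, and covers are connected. The normalization of a curve $\Gamma$ is $\Gamma^{\rm norm}$.
\item A vector bundle is big if the tautological line bundle on its projectivization is big.
\item We choose a countable algebraically closed field $k_0\subset\bC$ over which $X$ and $A$ are defined. All finite \'etale covers of $X$ are then defined over $k_0$. A complex point of a variety defined over a field $\kappa$ is \emph{$\kappa$-generic} if it lies on no proper subvariety defined over $\kappa$. \emph{Generic} means $k_0$-generic. Any two generic points are conjugate under ${\rm Aut}(\bC/k_0)$.
\item Pro-$p$ groups $G$ are topologically finitely generated, generation is understood topologically, and $\Phi(G)$ is the Frattini subgroup.
\item The letter $C$ denotes a constant that may change from line to line but never depends on the difference cover.
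\end{itemize}

\section{Technical preliminary}\label{sec:prelim}

\subsection{Symmetric differentials and covers}

\begin{lem}\label{lem:descent}
If a finite \'etale cover $X'$ of $X$ has a dominant rational map to a smooth projective variety with a symmetric differential, then $X$ has a symmetric differential.
\end{lem}

\begin{proof}
We may assume that $X'\to X$ is Galois. The pullback to $X'$ is nonzero and regular outside codimension two, hence regular. The product of its Galois translates is nonzero and descends to $X$.
\end{proof}

\begin{lem}\label{lem:count}
Assume that $\Omega_X$ is not big. There is a constant $C_1>0$ such that, for every \'etale cover $Y\to X$ of degree $N$ and every real $\lambda\ge1$,
\[
\limsup_{k\to\infty}\ k^{-2n}\sum_{0\le j<\lambda k}h^0(Y,\Sym^j\Omega_Y\otimes A^{2k})\le C_1N\lambda^{2n-1}.
\]
\end{lem}

\begin{proof}
Let $\xi$ be the tautological class on $P=\bP(\Omega_X)$, a variety of dimension $2n-1$. Choose a very ample divisor $H$ on $P$ such that $H-\xi$ and $H-2A$ are very ample, and a smooth member $S\in|H|$. Let $P_Y$ and $S_Y$ be the base changes to $Y$, and put $m=\lceil\lambda k\rceil$. For $j\le m$, restricting $k$ times to $S_Y$ gives
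\begin{align*}
h^0(P_Y,j\xi+2kA)\le h^0(P_Y,j\xi+kH)
&\le h^0(P_Y,j\xi)+\sum_{i=1}^k h^0(S_Y,j\xi+iH)\\
&\le h^0(P_Y,j\xi)+k\,h^0(S_Y,(m+k)H).
\end{align*}
The class $\xi$ is not big on $P_Y$, so the first terms add up to $o(k^{2n})$. By asymptotic Riemann--Roch, the second term is at most $CNk(m+k)^{2n-2}$ for large $k$. Summing over $j<m$ proves the lemma.
\end{proof}

\subsection{A factorization lemma}
We use the Shafarevich map of Campana and Koll\'ar (\cite{Cam94}, \cite[Chapter 3]{Kol95}). Given a homomorphism $\varrho$ from $\pi_1(X)$ to a group, there is a rational fibration of $X$ with two properties. The fundamental group of its general fiber has finite image under $\varrho$. It contracts every subvariety through a very general point whose normalization has fundamental group with finite image under $\varrho$.

The second half of the next proof follows the factorization argument given for linear groups by Deng and Yamanoi \cite[\S5.2]{DY24}. That argument uses only residual finiteness.

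\begin{lem}\label{lem:factor}
Let $\varrho:\pi_1(X)\to G$ be a homomorphism with dense image to a profinite group. Assume that $\varrho$ is trivial on $\pi_1(\Gamma^{\rm norm})$ for some curve $\Gamma$ through a generic point. Then there is a smooth projective variety $B$ with $\dim B<\dim X$ such that
\begin{enumerate}[label=\rm(\roman*)]
\item a finite \'etale cover of $X$ has a dominant rational map to $B$;
\item $\pi_1(B)$ maps with dense image to an open subgroup of $G$.
\end{enumerate}
\end{lem}

\begin{proof}
Spreading out $\Gamma^{\rm norm}\to X$ over $k_0$ gives a smooth proper family of curves which dominates $X$. The homomorphism $\varrho$ is trivial on every member, so the Shafarevich map has fibers of positive dimension. Pass to the cover attached to an open normal subgroup that meets the finite image of the fiber group trivially. Then take the Stein factorization and suitable birational models. We obtain a fibration $f:X\to B_0$ of smooth projective varieties such that $\dim B_0<\dim X$, the map $f$ is smooth over the complement $B_0^\circ$ of a simple normal crossing divisor, and $\varrho$ is trivial on the smooth fibers. Hence $\varrho$ induces a homomorphism $\pi_1(B_0^\circ)\to G$ with dense image.

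Each boundary component is dominated by a divisor of $X$, so a power of its meridian is trivial in $G$. The local fundamental groups at boundary points therefore have finite images, and these images form finitely many conjugacy classes. Choose an open normal subgroup $U$ that meets all of them trivially. Let $B^\circ\to B_0^\circ$ be the corresponding cover, and let $B$ be a smooth projective compactification of $B^\circ$ mapping to $B_0$. A meridian of $B\setminus B^\circ$ maps into $U$ and into one of the local groups, so it maps to $1$. Thus $\pi_1(B^\circ)\to U$ factors through $\pi_1(B)$. The cover of $X$ attached to $U$ dominates $B$.
\end{proof}

\section{A transcendence estimate}\label{sec:trans}

We now prove Theorem \ref{C}. A large Seshadri constant gives a large nonzero determinant of jets. An integrality argument shows that some Galois conjugate of this determinant is not too small. On the other hand, if $\Omega_X$ is not big, then all the relevant conjugates are very small.

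\subsection{Choice of a model}\label{sec:model}
Embed $X$ in a projective space by $|A|$. The embedding is defined over a finite extension $k_1\subset k_0$ of a purely transcendental field $\bQ(t)$, where $t=(t_1,\dots,t_s)$. Choose homogeneous coordinates $x_0,x_1,\dots$ such that $[x_0:\dots:x_n]$ defines a finite morphism $X\to\bP^n$. After multiplying the remaining coordinates by elements of $\bZ[t]$, we may assume that they are integral over $\bZ[t][x_0,\dots,x_n]$. Denote the coordinates on the second factor of $X\times X$ by $x_i'$, and put
\[
z=(x_1/x_0,\dots,x_n/x_0,\ x_1'/x_0',\dots,x_n'/x_0').
\]
An algebraic function of $(t,z)$ will be called \emph{integral} if it is integral over $\bZ[t,z]$. The symbol $\partial^\alpha$ denotes differentiation with respect to $z$.

We choose a nonzero $\fd\in\bZ[t,z]$ with the following two properties.
\begin{enumerate}[label=(\alph*)]
\item\label{it:eis} For each affine coordinate $y=x_i/x_0$ or $x_i'/x_0'$, the Taylor series $y(z+\fd h)$ in the variables $h$ has integral coefficients.
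\item\label{it:good} The variety $X$ spreads out to a smooth projective family over a finite \'etale cover of $\{\fd_1(t)\ne0\}$, for some factor $\fd_1\in\bZ[t]$ of $\fd$. On the square of each fiber, the map $z$ is finite \'etale over $\{\fd\neq0\}$.
\end{enumerate}
Property \ref{it:good} follows from generic smoothness, and \ref{it:eis} is Eisenstein's theorem. Indeed, let $P(z,y)=0$ be the minimal equation of $y$, and put $w=\partial P/\partial y\ne0$. Substitute $z+w^2h$ and $y+w\eta$, and divide by $w^2$. The resulting equation has integral coefficients and no constant term, and the coefficient of $\eta$ is $1$. So $\eta$ is a power series in $h$ with integral coefficients. It suffices to take $\fd$ divisible by the norms of the elements $w^2$.

Next we fix a compact torus
\[
\Theta=\{|t_i|=a_i,\ |z_j|=b_j\}\subset\bC^{s+2n},\qquad a_i,b_j\ge1,
\]
on which $\fd$ has no zero. Any radii for which one monomial of $\fd$ dominates the sum of the others will do.

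Now let $Z$ be a difference cover. All its data are defined over a finite extension $k_2$ of $k_1$. Put $K=k_2(Z)$, a finite extension of $\bQ(t,z)$. We call an embedding $\iota:K\to\bC$ \emph{admissible} if $\iota(t,z)\in\Theta$. It determines conjugate complex varieties $X^\iota$, $Y^\iota$, $Z^\iota$ and a point $w^\iota\in Z^\iota$. By \ref{it:good}, the varieties $X^\iota$ are fibers of one smooth family over a compact set, and this compact set does not depend on $Z$.

We give $L$ the metric pulled back from $\mathcal O(1,1)$ on $\bP^n\times\bP^n$. Distances on $Z^\iota$ are measured with the pullback of the Fubini--Study metric of $X^\iota\times X^\iota$. A section $u$ of $L^k$ is identified with the function $u/(x_0x_0')^k$ when we differentiate it.

\subsection{Denominators}
The next lemma is an elementary form of the Dwork--Robba estimate \cite{DR79}.

\begin{lem}\label{lem:denom}
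If $f\in K$ is integral, then $(e^4\fd)^{|\alpha|}\,\partial^\alpha f/\alpha!$ is integral for every $\alpha$.
\end{lem}

\begin{proof}
Take an absolute value on $K$ lying over a prime element of $\bZ[t,z]$. It suffices to show that $|\partial^\alpha f/\alpha!|\le|e^4\fd|^{-|\alpha|}$. Embed $K$ isometrically in a complete algebraically closed field $\Omega$. The embedding defines a point $w\in Z(\Omega)$. By \ref{it:eis}, the local inverse of $z$ at the image of $w$ in $X\times X$ converges on the open polydisc of radius $|\fd|$.

Consider a $\bZ/p$-torsor over a closed polydisc of radius $r\in|\Omega^*|$. Since the Tate algebra is factorial, the torsor is obtained by extracting a $p$-th root of a unit. Up to a constant, this unit is $1+g$, where $g$ vanishes at the center and $\sup|g|<1$. On the polydisc of radius $|p|^2r$ we have $\sup|g|<|p|^2$. The binomial series for $(1+g)^{1/p}$ converges there, so the torsor becomes trivial.

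The cover $\widetilde Y\times\widetilde Y\to X\times X$ is a tower of $\log_p(e^2)$ such torsors, and it dominates $Z$. Hence the local inverse of $z$ at $w$ converges on the open polydisc of radius $|e^4\fd|\le1$. On this polydisc all elements of $\bZ[t,z]$ are bounded by $1$, and therefore so is $f$. Cauchy's inequalities give the result.
\end{proof}

\subsection{A Schwarz lemma}

\begin{lem}\label{lem:schwarz}
There is a constant $C_2>1$, independent of $Z$, with the following property. Let $\iota$ be admissible, and let $u\in H^0(Z^\iota,L^k)$ satisfy $\sup\|u\|\le1$. Then
\[
|\partial^\alpha u(w^\iota)/\alpha!|\le C_2^{\,k+|\alpha|}.
\]
Moreover, there is $g\in T$, depending only on $\iota$, such that if $u$ vanishes to order $m$ along $g\Delta^\iota$, then
\[
|\partial^\alpha u(w^\iota)/\alpha!|\le C_2^{\,k+|\alpha|}\exp\big(-C_2^{-1-\diam Q}\,m\big).
\]
\end{lem}

\begin{proof}
By \ref{it:good} and compactness, $z$ identifies a neighborhood $W$ of $w^\iota$ with a polydisc of fixed radius. We may choose this radius so that $W$ has bounded diameter and $\|x_0x_0'\|$ is bounded below on $W$. The first inequality is then Cauchy's.

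The group $\pi_1(X^\iota)$ is generated by loops of bounded length. Hence the image of $w^\iota$ in $Y^\iota\times Y^\iota$ can be joined to the diagonal by a path of length at most $C(1+\diam Q)$. The preimage of the diagonal in $Z^\iota$ is $\bigcup_{g\in T}g\Delta^\iota$. Lifting the path, we find $g\in T$ such that every point of $W$ is within distance $C(1+\diam Q)$ of $g\Delta^\iota$.

By compactness again, the manifolds $X^\iota\times X^\iota$ have coordinate balls of uniform size, on which $L$ has a frame with norm bounded above and below. These balls lift to $Z^\iota$. Fix a small $r_0>0$, and let $M(a)$ be the supremum of $\log\|u\|$ on the ball of radius $r_0$ about $a$. The Schwarz lemma and Hadamard's three circles theorem give a uniform $\theta\in(0,1)$ such that
\[
M(a)\le Ck-m\quad\text{if }a\in g\Delta^\iota,\qquad
M(b)\le Ck+\theta M(a)\quad\text{if }d(a,b)\le r_0.
\]
After $r\le C(1+\diam Q)$ steps we obtain $\log\|u\|\le Ck/(1-\theta)-\theta^rm$ on $W$. The second inequality follows from Cauchy's.
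\end{proof}

\begin{rem}
The commutativity of $T$ is essential here. We have no control over the position of $w^\iota$ in its fiber over $Y^\iota\times Y^\iota$. Since $Z\to Y\times Y$ is Galois, every point of that fiber is equally close to a copy of $\Delta$.
\end{rem}

\subsection{The interpolation determinant}

\begin{thm}\label{thm:seshadri}
If $\Omega_X$ is not big, then $\varepsilon(L)\le C^{1+\diam Q}(1+\log e)^{2n-1}$ for every difference cover.
\end{thm}

\begin{proof}
\noindent\emph{Step 1: parameters.}
Put $N=|Q|$. Since $Q$ is a quotient of the fixed finitely generated group $\pi_1(X)$, we have $N\le C^{1+\diam Q}$. Put $\ell=\varepsilon(L)/2$ and define $\lambda>0$ by
\begin{equation}\label{eq:lambda}
C_1N\lambda^{2n-1}=\frac{\ell^{2n}}{4\,(2n)!}.
\end{equation}
We may assume that $\ell\ge1$ and $\lambda\ge1$, since otherwise $\ell\le CN$. For a large integer $k$, put
\[
\mu=\lfloor\ell k\rfloor,\qquad m=\lceil\lambda k\rceil,\qquad J=\binom{\mu+2n}{2n}\sim\frac{(\ell k)^{2n}}{(2n)!}.
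\]
The sections of $L^k$ that vanish to order $m$ along $\Delta$ form a subspace of codimension at most $\sum_{j<m}h^0(Y,\Sym^j\Omega_Y\otimes A^{2k})$. By Lemma \ref{lem:count} and \eqref{eq:lambda}, this is at most $J/2$ for large $k$. The same bound holds for every $g\Delta^\iota\subset Z^\iota$, because these dimensions are unchanged by field extension.

\smallskip
\noindent\emph{Step 2: the determinant.}
The ring $\bigoplus_kH^0(Z_{k_2},L^k)$ is a finite module over $k_2[x_ix_j':0\le i,j\le n]$. Choose homogeneous generators, and multiply them by elements of $\bZ[t]$ so that they become integral over $\bZ[t][x_ix_j']$. Their integral equations show that their sup norms on $Z^\iota$ are at most a constant $c_Z\geq 1$, for all admissible $\iota$. Multiplying the generators by monomials, we obtain for every $k$ a spanning set of $H^0(Z,L^k)$. Its elements give integral functions and have sup norm at most $c_Z$.

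Since $\ell<\varepsilon(L)$, the bundle $L^k$ separates $\mu$-jets at a generic point for large $k$ \cite[Theorem 5.1.17]{Laz04}. So the spanning set contains sections $u_1,\dots,u_J$ such that
\[
\mathcal D=\det\big(\partial^\alpha u_j/\alpha!\big)_{|\alpha|\le\mu,\ 1\le j\le J}\in K
\]
is nonzero.

\smallskip
\noindent\emph{Step 3: the lower bound.}
By Lemma \ref{lem:denom}, the element $(e^4\fd)^{\mu J}\mathcal D$ is integral. Its norm to $\bQ(t,z)$ is a nonzero polynomial with integer coefficients. The radii of $\Theta$ are at least $1$, so the maximum modulus of this polynomial on $\Theta$ is at least $1$. Points with algebraically independent coordinates are dense in $\Theta$, and at such a point the norm is the product of the values under the corresponding embeddings of $K$. Hence some admissible $\iota$ satisfies $|\iota((e^4\fd)^{\mu J}\mathcal D)|\ge1/2$. For this $\iota$,
\begin{equation}\label{eq:lower}
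\log|\iota(\mathcal D)|\ge-C\mu J(1+\log e).
\end{equation}

\smallskip
\noindent\emph{Step 4: the upper bound.}
Let $E$ be the endomorphism of $\bC^J$ which sends $(c_j)$ to the $\mu$-jet of $\sum c_ju_j^\iota$ at $w^\iota$. Its determinant is $\iota(\mathcal D)$. By Lemma \ref{lem:schwarz}, its operator norm is at most $\Lambda=J^2c_ZC_2^{k+\mu}$.

Let $g$ be as in that lemma. By Step 1, the vectors for which $\sum c_ju_j^\iota$ vanishes to order $m$ along $g\Delta^\iota$ form a subspace of dimension at least $J/2$. On this subspace the norm of $E$ is at most $\Lambda\exp(-C_2^{-1-\diam Q}m)$. Hadamard's inequality, in an orthonormal basis adapted to the subspace, gives
\begin{equation}\label{eq:upper}
\log|\iota(\mathcal D)|\le J\log\Lambda-\tfrac12J\,C_2^{-1-\diam Q}\,m.
\end{equation}

Compare \eqref{eq:lower} with \eqref{eq:upper}, divide by $Jk$, and let $k\to\infty$. The constant $c_Z$ disappears, and we get
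\[
\lambda/\ell\le C^{1+\diam Q}(1+\log e).
\]
By \eqref{eq:lambda} we have $\ell=4(2n)!\,C_1N(\lambda/\ell)^{2n-1}$, and the theorem follows.
\end{proof}

\section{Curves of small degree on difference covers}\label{sec:curves}

Throughout this section $Z$ is a difference cover, and $D$ is the smallest $L$-degree of a curve through a generic point of $Z$. A curve of degree at most $D$ will be called \emph{small}.

\subsection{The fibration generated by small curves}

\begin{lem}\label{lem:EKL}
We have $D\le(2n\,\varepsilon(L))^{2n}$.
\end{lem}

\begin{proof}
The bundle $L$ is ample and globally generated. Cutting by divisors through the point, we see that an $r$-dimensional subvariety $V$ through a generic point contains a curve through that point of degree at most $L^r\cdot V$. So $L^r\cdot V\ge D$. By \cite[Theorem 3.1]{EKL95}, if $(L^r\cdot V)^{1/r}\ge r\alpha$ for all such $V$, then $\varepsilon(L)\ge\alpha$. We apply this with $\alpha=D^{1/2n}/2n$.
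\end{proof}

The next lemma is a version of Nadel's product theorem \cite{Nad91}. We include a proof because our curves are not rational.

\begin{lem}\label{lem:chain}
There is a $T$-equivariant dominant rational map $\sigma:Z\dashrightarrow M$ over $k_0$ which contracts every small curve through a generic point, and whose general fiber has $L$-degree at most $(2nD)^{2n}$.
\end{lem}

\begin{proof}
\noindent\emph{Step 1: construction of $\sigma$.}
Let $z_0$ be a generic point, and put $\kappa=\overline{k_0(z_0)}$. Consider sequences $z_0,\Gamma_1,z_1,\dots,\Gamma_j,z_j$, where $\Gamma_i$ is a small curve through $z_{i-1}$, and $z_i\in\Gamma_i$ is generic over the field of definition of all the preceding data. Let $V_i$ be the smallest subvariety defined over $\kappa$ that contains $z_i$. It contains $\Gamma_i$, and hence $V_{i-1}$. We call the sequence a \emph{chain} if all the inclusions $V_{i-1}\subset V_i$ are strict, and we call $V_j$ its \emph{end}. A chain has length at most $2n$. Among the chains that cannot be extended, choose one whose end $V$ has the smallest dimension.

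Every small curve through $z_j$ lies in $V$. By conjugation, the same holds at every $\kappa$-generic point $z'$ of $V$. Such a point is generic in $Z$, because $z_0\in V$.

Take a chain that starts at $z'$ and cannot be extended, and let $V'$ be its end. Conjugating over $\kappa'=\overline{k_0(z')}$ does not change $V'$, so we may assume that the chain is algebraically independent from $\kappa\kappa'$ over $\kappa'$. By induction, all its points are then $\kappa$-generic points of $V$. Its last point is generic in $V'$ over $\kappa\kappa'$. Hence $V'\subset V$, and $V'=V$ by minimality.

All generic points are conjugate. So at every generic point $z$, the chains that cannot be extended have a common end $V(z)$, which is defined over $k_0(z)$. Moreover $V(z')=V(z)$ for $z'$ generic in $V(z)$. Thus $z\mapsto V(z)$ is a rational map $\sigma$ to a Chow variety, and its fiber through $z$ is $V(z)$. It is equivariant because $T$ preserves degrees. It contracts the small curves through $z$ because each of them begins a chain.

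\smallskip
\noindent\emph{Step 2: the degree of $V=V(z_0)$.}
Let $k'\subset\kappa$ be the algebraic closure of $k_0(\sigma(z_0))$. Then $V$ is defined over $k'$, and $z_0,\dots,z_j$ are $k'$-generic points of $V$. Replace $V$ by a resolution over $k'$, and the $V_i$ and $\Gamma_i$ by their strict transforms. Let $u$ be a nonzero section of $L^k$ on $V$, defined over $\kappa$.

Spread out $u$ and the $V_i$ over a smooth affine $k'$-variety. The family obtained from $V_i$ dominates $V$. In this situation the differentiation lemma \cite[Proposition 2.3]{EKL95} gives a section $u'$ of $L^k$, defined over $\kappa$, which does not vanish on $V_i$ and satisfies
\[
\mult_{V_{i-1}}u'\ge\mult_{V_{i-1}}u-\mult_{V_i}u.
\]
Since $u'(z_i)\ne0$, the section $u'$ does not vanish on $\Gamma_i$. So its multiplicity at $z_{i-1}$ is at most $kD$. Summing over $i$, we find $\mult_{z_0}u\le2nkD$ for every $u$. Writing $f=\dim V$, we get $h^0(V,L^k)\le\binom{2nkD+f}{f}$ for all $k$. Hence $L^f\cdot V\le(2nD)^f$.
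\end{proof}

\subsection{Small monodromy}
We use the following theorem of Prokhorov and Shramov \cite[Theorem 4.2]{PS16}, which is unconditional by \cite{Bir21}. A finite group acting on a smooth projective rationally connected variety has a subgroup with a fixed point, whose index is bounded in terms of the dimension. Fixed point theorems are combined with the maximal rationally connected fibration in a similar way in \cite{KZ24}.

\begin{proposition}\label{prop:curve}
Assume that $T$ is elementary abelian and that $H^0(Y,\Omega_Y)=0$. Then there is a curve $\Gamma_1\subset Y$ through a generic point such that $A\cdot\Gamma_1\le D$ and the image of $\pi_1(\Gamma_1^{\rm norm})$ in $T$ has order at most $CD^{2n}$. Here $C$ depends only on $n$ and $p$.
\end{proposition}

\begin{proof}
Let $\sigma:Z\dashrightarrow M$ be as in Lemma \ref{lem:chain}, and let $M\dashrightarrow R$ be the maximal rationally connected fibration. We choose smooth projective models over $k_0$ on which $T$ acts. By \cite{GHS03}, the variety $R$ is not uniruled. Let $\rho:Z\dashrightarrow R$ be the composite map, and let $T_M\subset T_R$ be the kernels of the actions of $T$ on $M$ and on $R$.

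\smallskip
\noindent\emph{Step 1: $|T_R|\le CD^{2n}$.}
The group $T_M$ acts freely on a general fiber of $\sigma$, and $L$ descends to the quotient. So $|T_M|\le(2nD)^{2n}$. The group $T_R/T_M$ acts faithfully on a general fiber of $M\dashrightarrow R$. A subgroup of bounded index fixes a point and acts faithfully on the tangent space there. Being elementary abelian, this subgroup has order at most $p^{2n}$.

\smallskip
\noindent\emph{Step 2: $\rho$ is defined along small curves.}
Let $\Gamma$ be a small curve through a generic point $z$. It is contracted to the generic point $r=\rho(z)$. Resolve $\rho$ by a sequence of blow-ups $\widehat Z\to Z$ with smooth centers. The fiber of $\widehat Z$ over a point of $\Gamma$ is rationally chain connected, and its image in $R$ contains $r$. No rational curve passes through $r$, so this image is $\{r\}$. Hence $\rho$ is a morphism near $\Gamma$.

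\smallskip
\noindent\emph{Step 3: splitting the curve.}
Pull back a very ample linear system on $R/T$ to $Z$. Its members are $T$-invariant, so they come from divisors $E$ on $Y\times Y$. By Step 2 we have $E\cdot\Gamma=0$. Since $H^1(Y,\mathcal O_Y)=0$, we can write
\[
E\sim{\rm pr}_1^*E_1+{\rm pr}_2^*E_2.
\]
By restricting to general slices, we may take $E_1$ and $E_2$ effective and defined over $k_0$. Each projection of $\Gamma$ to $Y$ is a point or a curve through a generic point. So both summands have nonnegative degree on $\Gamma$, and both degrees are zero.

By symmetry we may assume that the first projection $\Gamma_1$ of $\Gamma$ is a curve. Then $A\cdot\Gamma_1\le D$ and $E_1\cdot\Gamma_1=0$. Let $(y,y')$ be the image of $z$ in $Y\times Y$, and let $\Gamma'\ni z$ be an irreducible component of the preimage of $\Gamma_1\times\{y'\}$ in $Z$. We have $E\cdot\Gamma'=0$, so $\rho$ contracts $\Gamma'$ to $r$. The stabilizer of $\Gamma'$ in $T$ therefore fixes the generic point $r$, and so it lies in $T_R$. The restriction of $Z$ to $Y\times\{y'\}$ is $\widetilde Y$. Hence this stabilizer is the image of $\pi_1(\Gamma_1^{\rm norm})$ in $T$, and Step 1 concludes the proof.
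\end{proof}

\section{Groups of Golod--Shafarevich type}\label{sec:GS}

We need a class of groups that is stable under passing to open subgroups and under imposing a controlled number of relations. The notions of weighted rank and weighted index used below are due to Ershov and Jaikin-Zapirain \cite{EJ13}, as is the method of Lemma \ref{lem:quotient}.

\subsection{Weighted rank and index}
A \emph{$p$-filtration} of a pro-$p$ group $G$ is a sequence of open subgroups $G=G_1\supset G_2\supset\cdots$ with trivial intersection, such that $[G_i,G_j]\subset G_{i+j}$ and $G_i^p\subset G_{pi}$. Put $\deg g=\sup\{i:g\in G_i\}$, and let $0<t<1$. The \emph{weight} of a subset $S$ is $w_t(S)=\sum_{s\in S}t^{\deg s}$. For a closed subgroup $U$, put
\[
\rk_tU=\inf\{w_t(S):S\text{ generates }U\},\qquad U_i=U\cap G_i,\qquad c_i(U)=\dim_{\bF_p}U_i/U_{i+1}.
\]
For closed subgroups $V\subset U$, put
\[
[U:V]_t=\prod_{i\ge1}\big(1+t^i+\dots+t^{(p-1)i}\big)^{c_i(U)-c_i(V)}\in[1,\infty].
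\]
The exponent is also given by
\begin{equation}\label{eq:exponent}
c_i(U)-c_i(V)=\log_p[U_iV:U_{i+1}V].
\end{equation}
The weighted index is multiplicative in towers, nondecreasing in $t$, and at most the usual index. For a closed subgroup $R$, the definition gives
\begin{equation}\label{eq:index}
[G:R]_t=\sup_j\,[G:RG_j]_t,\qquad[G_j:R\cap G_j]_t\le[G:R]_t.
\end{equation}

\begin{dfn}\label{def:type}
A pro-$p$ group $G$ is \emph{of Golod--Shafarevich type} if it has a $p$-filtration and there are numbers $0<a<b<1$ and $\delta>0$ such that
\[
\rk_tU\ge\delta\,[G:U]_t\qquad\text{for all open subgroups }U\text{ and all }t\in[a,b].
\]
\end{dfn}

Such a group is infinite, since the trivial group has rank zero. Its open subgroups, with the induced filtrations, are again of Golod--Shafarevich type.

\begin{lem}\label{lem:quotient}
Let $U$ be a pro-$p$ group with a $p$-filtration, and let $N$ be the closed normal subgroup generated by a subset $S$. Give $U/N$ the image filtration. Then, for every open subgroup $V\supset N$,
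\[
[U/N:V/N]_t=[U:V]_t,\qquad\rk_t(V/N)\ge\rk_tV-w_t(S)\,[U:V]_t.
\]
\end{lem}

\begin{proof}
The equality follows from \eqref{eq:exponent}. For the inequality, we first show that $N$ is normally generated in $V$ by a set of weight at most $w_t(S)[U:V]_t$. By induction along a subnormal series, we may assume that $V$ is normal of index $p$. Let $i$ be the unique integer with $c_i(U)>c_i(V)$, and choose $x\in U_i\setminus V$. For $s\in S$, put $s_0=s$ and $s_j=[s_{j-1},x]$. The subgroup generated by $s_0,\dots,s_{p-1}$ contains the conjugates of $s$ by $1,x,\dots,x^{p-1}$. So the elements $s_j$, for $s\in S$ and $j<p$, normally generate $N$ in $V$. Since $\deg s_j\ge\deg s+ji$, they have the required weight.

A generating set of $V/N$ lifts to $V$ without change of weight. Together with the set just constructed it spans $V/\Phi(V)$, and therefore it generates $V$.
\end{proof}

\begin{lem}\label{lem:GStype}
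A Golod--Shafarevich pro-$p$ group is of Golod--Shafarevich type.
\end{lem}

\begin{proof}
Let $F$ be the free pro-$p$ group of rank $d$ with its Zassenhaus filtration. The weighted Schreier formula \cite{EJ13} states that
\[
\rk_tV-1=(dt-1)\,[F:V]_t
\]
for every open subgroup $V$; see also \cite{Ers12}. Let $N$ be the closed normal subgroup generated by $\mathcal R$. By Lemma \ref{lem:quotient},
\[
\rk_t(V/N)\ge\big(dt-1-w_t(\mathcal R)\big)\,[F/N:V/N]_t
\]
for every open $V\supset N$. By \eqref{eq:GS} and continuity from the left, the first factor has a positive lower bound on some interval.
\end{proof}

\subsection{Growth and diameter}

\begin{lem}\label{lem:growth}
Let $G$ be as in Definition \ref{def:type}, and let $a<\tau<b$. There is $\beta>1$ such that, for infinitely many $j$,
\[
\log[G_j:\Phi(G_j)]_\tau\ge\frac\delta2\exp\big(\beta^{j-1}/2\big).
\]
\end{lem}

\begin{proof}
Write $c_i=c_i(G)$. Lifts of bases of the quotients $G_i/G_{i+1}$, for $i\ge j$, generate $G_j$. Hence $\sum_{i\ge j}c_ia^i\ge\rk_aG_j\ge\delta$ for every $j$, and the series $\sum c_ia^i$ diverges. Choose $1<\beta<\tau/a$. Then $c_{j-1}\tau^{j-1}\ge\beta^{j-1}$ for infinitely many $j$. Since $\log(1+x)\ge x/2$ on $[0,1]$, these $j$ satisfy $[G:G_j]_\tau\ge\exp(\beta^{j-1}/2)$.

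Now lift a basis of $G_j/\Phi(G_j)$ that is adapted to the image filtration. The lifts generate $G_j$. By \eqref{eq:exponent} and the same inequality for the logarithm,
\[
\log[G_j:\Phi(G_j)]_\tau\ge\tfrac12\rk_\tau G_j\ge\tfrac\delta2[G:G_j]_\tau.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:diam}
For a pro-$p$ group $G$ with a $p$-filtration, there is a constant $C$ such that $\diam(G/G_j)\le C^j$ for all $j$.
\end{lem}

\begin{proof}
Let $Q=G/G_j$, with lower $p$-central series $P_1=Q$ and $P_{i+1}=[P_i,Q]P_i^p$. Then $P_j=1$. Any generating set of $Q$ contains a generating subset $s_1,\dots,s_d$ with $d\le\dim G/\Phi(G)$. Let $l_i$ be the least integer such that every class in $P_i/P_{i+1}$ is represented by a word of length at most $l_i$. We have $l_1\le pd$.

The commutator induces a bilinear map $P_i/P_{i+1}\times Q/P_2\to P_{i+1}/P_{i+2}$, and the $p$-th power map on $P_i$ is a homomorphism modulo $[P_i,Q]$. So every class in $P_{i+1}/P_{i+2}$ has the form $[y_1,s_1]\cdots[y_d,s_d]\,y_0^p$ with $y_0,\dots,y_d\in P_i$. This class depends only on the $y_r$ modulo $P_{i+1}$. Hence $l_{i+1}\le(2d+p)l_i+2d$. The diameter is at most $l_1+\dots+l_{j-1}$, and the lemma follows.
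\end{proof}

\section{Existence of symmetric differentials}\label{sec:proof}

\subsection{Proof of the main theorem}
By Lemmas \ref{lem:descent} and \ref{lem:GStype}, the following statement implies Theorem \ref{A}.

\begin{thm}\label{thm:main}
Let $X$ be a smooth complex projective variety. Assume that a finite index subgroup of $\pi_1(X)$ maps with dense image to a pro-$p$ group of Golod--Shafarevich type. Then a finite \'etale cover of $X$ has a dominant rational map to a smooth projective variety $B$ of positive dimension such that $\Omega_B$ is big or $H^0(B,\Omega_B)\ne0$.
\end{thm}

\begin{proof}
\noindent\emph{Step 1: a minimal variety.}
Let $\mathcal B$ be the class of smooth projective varieties that are rationally dominated by a finite \'etale cover of $X$. The fundamental group is a birational invariant, so a variety dominated by a finite \'etale cover of a member of $\mathcal B$ is again in $\mathcal B$. Among the members of $\mathcal B$ whose fundamental group maps densely to a pro-$p$ group of Golod--Shafarevich type, choose one of minimal dimension $n$. We have $n\ge1$, since such groups are infinite.

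We rename this variety $X$ and the group $G$. Fix a filtration and numbers $a,b,\delta$ as in Definition \ref{def:type}, and put $\tau=(a+b)/2$. Suppose that the theorem fails. Then $\Omega_X$ is not big, and $H^0(Y,\Omega_Y)=0$ for every finite \'etale cover $Y$ of $X$.

\begin{claim}\label{claim}
Let $\Gamma\subset X$ be a curve through a generic point with $A\cdot\Gamma\le D$. Let $R$ be the closure of the image of $\pi_1(\Gamma^{\rm norm})$ in $G$. Then $[G:R]_\tau\le D^2/\delta$.
\end{claim}

\begin{proof}[Proof of the claim]
The genus of $\Gamma^{\rm norm}$ is at most $D^2/2$, so $R$ is generated by at most $D^2$ elements. Suppose that $[G:R]_\tau>D^2/\delta$. By \eqref{eq:index}, there is an open subgroup $U\supset R$ such that
\[
\delta':=\delta[G:U]_\tau-D^2>0.
\]
Let $N$ be the closed normal subgroup of $U$ generated by $R$. For $t\in[\tau,b]$ and an open subgroup $N\subset V\subset U$, Lemma \ref{lem:quotient} gives
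\[
\rk_t(V/N)\ge\big(\delta[G:U]_t-D^2\big)[U:V]_t\ge\delta'\,[U/N:V/N]_t.
\]
So $U/N$ is of Golod--Shafarevich type.

The curve $\Gamma^{\rm norm}$ lifts to the cover of $X$ attached to $U$, and its fundamental group has trivial image in $U/N$. By Lemma \ref{lem:factor}, there is a member of $\mathcal B$ of dimension less than $n$ whose fundamental group maps densely to an open subgroup of $U/N$. This contradicts the minimality of $n$.
\end{proof}

\noindent\emph{Step 2: an upper bound for the degree of curves.}
Let $H=G_j$. Let $\widetilde Y\to Y\to X$ be the covers attached to the open normal subgroups $\Phi(H)\subset H$. Then $T=H/\Phi(H)$ is elementary abelian and $Q=G/G_j$. Let $Z$ be the difference cover, and let $D$ be the smallest degree of a curve through a generic point of $Z$.

By Schreier's inequality, $H$ is generated by at most $C|Q|$ elements. Hence
\[
\log e=\log|Q|+\log|T|\le C|Q|\le C^{1+\diam Q}.
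\]
Lemma \ref{lem:EKL}, Theorem \ref{thm:seshadri} and Lemma \ref{lem:diam} now give
\begin{equation}\label{eq:Dupper}
\log D\le C(1+\diam Q)\le C^j.
\end{equation}

\smallskip
\noindent\emph{Step 3: a lower bound.}
Let $\Gamma_1\subset Y$ be the curve given by Proposition \ref{prop:curve}. Let $\Gamma$ be its image in $X$, and let $R$ be as in Claim \ref{claim}. The curve $\Gamma_1^{\rm norm}$ is a connected component of $\Gamma^{\rm norm}\times_XY$. So, with compatible base points, its fundamental group has dense image in $R\cap H$. Put $S=(R\cap H)\Phi(H)$. Proposition \ref{prop:curve} says that $|S/\Phi(H)|\le CD^{2n}$. By \eqref{eq:index} and Claim \ref{claim},
\[
[H:\Phi(H)]_\tau=[H:S]_\tau\,[S:\Phi(H)]_\tau\le[G:R]_\tau\,|S/\Phi(H)|\le CD^{2n+2}.
\]
Together with \eqref{eq:Dupper}, this shows that $\log[G_j:\Phi(G_j)]_\tau\le C^j$ for all $j$. By Lemma \ref{lem:growth}, the left side is doubly exponential in $j$ along a subsequence. This contradiction proves the theorem.
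\end{proof}

\subsection{The inequality for Betti numbers}

\begin{proof}[Proof of Corollary \ref{B}]
We may assume that $\dim X>0$. Put $d=b_1(Y,\bF_p)$ and $r=b_2(Y,\bF_p)\ge1$, and suppose that $d^2>4r$. Then $d\ge3$. Let $G$ be the pro-$p$ completion of $\pi_1(Y)$. We have $H^1(G,\bF_p)=H^1(Y,\bF_p)$, and $H^2(G,\bF_p)$ injects into $H^2(Y,\bF_p)$. So a minimal presentation of $G$ has $d$ generators and at most $r$ relators, all of degree at least $2$. At $t=2/d$ we have
\[
1-dt+rt^2=-1+4r/d^2<0.
\]
Thus $G$ is Golod--Shafarevich, and $X$ has a symmetric differential by Theorem \ref{A}. This proves the inequality.

If a cell decomposition of $X$ has $c$ cells of dimension two, then $b_2(Y,\bF_p)\le c\deg(Y/X)$ for every $p$. The minimal number of generators of $H_1(Y,\bZ)$ is $\max_pb_1(Y,\bF_p)$, so it is at most $2\sqrt{c\deg(Y/X)}$.
\end{proof}

\end{document}
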